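\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}

\title{Global convergence of the {DFP} method\\ under arbitrary {Wolfe} constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Whether the Davidon--Fletcher--Powell (DFP) method with a Wolfe line search minimizes every smooth strongly convex function is one of the oldest questions about quasi-Newton methods.
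Liu, Wang, Wen, Zhang, and Yuan (2026) showed that it can fail on a function of class $C^2$, for line-search parameters $c_1<2/3\le c_2$.
We prove that it never fails when the Hessian is Lipschitz continuous.
In every dimension, for all $0<c_1<c_2<1$, from every starting point and every positive definite initial matrix, and for every choice of weak Wolfe steps, the unmodified method converges $R$-linearly and its matrices and their inverses stay bounded.
The convergence is superlinear if $c_1<1/2$ and unit steps are tried first.
The regularity hypothesis is sharp on the H\"older scale: for every pair $0<c_1<c_2<1$ we construct a strongly convex function on $\R^2$, whose Hessian is H\"older continuous with every exponent below one, on which a strong Wolfe run keeps its gradients away from zero.
The convergence proof rests on a nonlinear substitute for the trace, built from the exact minimizers of the objective on a flag of affine subspaces containing the search line.
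\end{abstract}

\section{Introduction}

The DFP method~\cite{davidon,fp} was the first quasi-Newton method.
Powell~\cite{powell1971} proved in 1971 that it converges on strongly convex functions when the line searches are exact.
For the inexact searches used in practice, he proved convergence of the BFGS method~\cite{powell1976}.
Byrd, Nocedal, and Yuan~\cite{bny} extended that theorem to the whole convex Broyden class, with DFP as the only exception.
The missing case is recorded as an open question in Nocedal's survey~\cite{nocedal1992}.
Positive results of Yuan, Xu, Pu, and others, reviewed in~\cite{lwwzy}, either alter the line search or assume something about the run, such as finite total step length or eventually monotone gradient norms.

Liu, Wang, Wen, Zhang, and Yuan~\cite{lwwzy} recently showed that the answer is negative in the class $C^2$.
For $c_1<2/3\le c_2$ they constructed a strongly convex function on $\R^2$ and a strong Wolfe run that accumulates on a circle.
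We recall, but have not been able to confirm, that a revised version of their paper adds two statements: the Hessian of their example is H\"older continuous with exponent $1/2$, and \emph{in two variables} strong Wolfe runs converge if the Hessian is locally Lipschitz.
We claim no priority for either statement.
These results do not decide whether DFP converges on smooth strongly convex functions of three or more variables, even polynomials.

This paper shows that it does, and identifies the H\"older exponent at which convergence sets in.

\begin{theorem}
\label{thm:main}
Let $f\in C^2(\R^n)$ be convex. Suppose that $\cL=\{x:f(x)\le f(x_0)\}$ is bounded and that $\nabla^2f$ is positive definite and Lipschitz continuous on $\cL$.
Let $0<c_1<c_2<1$ and $H_0\succ0$.
Then every DFP run from $(x_0,H_0)$ whose steps satisfy the weak Wolfe conditions either reaches the minimizer $x_*$ in finitely many steps or has the following properties:
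\begin{enumerate}
\item[(i)] $x_k\to x_*$ $R$-linearly;
\item[(ii)] the matrices $H_k$ and $H_k^{-1}$ are bounded;
\item[(iii)] if $c_1<1/2$, the unit step satisfies the strong Wolfe conditions for all large $k$; if it is then taken, the convergence is $Q$-superlinear.
\end{enumerate}
\end{theorem}

In particular, the theorem covers every strongly convex function of class $C^3$.

\begin{theorem}
\label{thm:sharp}
Let $0<c_1<c_2<1$ and $0<\epsilon<1$.
There exist $f\in C^2(\R^2)$ and a constant $C$ with $\|\nabla^2f-I\|\le\epsilon$ everywhere and
\begin{equation}
\label{eq:modulus}
\|\nabla^2f(x)-\nabla^2f(x')\|\le C\,t\log^2t\qquad\text{whenever }0<t=\|x-x'\|\le e^{-2},
\end{equation}
and a DFP run on $f$ that satisfies the strong Wolfe conditions with constants $(c_1,c_2)$ and has $\lim_k\|\nabla f(x_k)\|>0$.
\end{theorem}

Thus Lipschitz continuity in Theorem~\ref{thm:main} cannot be replaced by H\"older continuity with any exponent below one, however small $c_2$ is.
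Adding squares of further variables extends the example to every $n\ge2$.

Our starting point is the construction of Diao~\cite{diao}, who showed that BFGS-type methods can fail on nonconvex functions for all Wolfe constants.
Building on Dai~\cite{dai2002}, he uses conjugacy after an exact step to fix the headings of an orbit with non-decaying gradients.
Only afterwards does he interpolate an objective and tune the line-search ratios.
Theorem~\ref{thm:sharp} carries this scheme over to DFP. It borrows from~\cite{lwwzy} the circular limit set, the two-step alternation, and the interpolation by disjoint bumps.

Theorem~\ref{thm:main} comes from asking what such an orbit requires.
The DFP update treats every step as if it had been exact (Lemma~\ref{lem:update}), and a non-decaying orbit needs $B_k=H_k^{-1}$ to grow faster than linearly in $k$.
We exclude this growth by expanding $B_k$ in terms of the gradients at exact minimizers of $f$ on nested subspaces.
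The resulting \emph{flag trace} is the new tool of the paper.
The use of $\tr B_k$ for DFP goes back to Powell~\cite{powell1971}, and sums of gradient outer products represent BFGS matrices in the examples of Mascarenhas~\cite{mascarenhas}.
Our last step follows the trace--determinant argument of Byrd and Nocedal~\cite{bn} and the criterion of Dennis and Mor\'e~\cite{dm}.

Section~\ref{sec:ls} fixes the method and the line search.
Section~\ref{sec:flag} defines the flag trace, and Section~\ref{sec:var} bounds its variation.
Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.
Section~\ref{sec:orbit}, which is independent of Sections~\ref{sec:flag}--\ref{sec:proof}, proves Theorem~\ref{thm:sharp}.
Appendix~\ref{sec:app} justifies differentiating flag decompositions.

\section{Line search and the DFP update}
\label{sec:ls}

Write $g_k=\nabla f(x_k)$, $s_k=x_{k+1}-x_k$, $y_k=g_{k+1}-g_k$, and $\sigma_k=\ip{s_k}{y_k}$.
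A \emph{DFP run} is a sequence with
\begin{equation}
\label{eq:dfp}
s_k=-\alpha_kH_kg_k,\quad\alpha_k>0,\qquad
H_{k+1}=H_k-\frac{H_ky_ky_k\T H_k}{\ip{y_k}{H_ky_k}}+\frac{s_ks_k\T}{\sigma_k}.
\end{equation}
The \emph{weak Wolfe conditions} are
\[
f(x_{k+1})\le f(x_k)+c_1\ip{g_k}{s_k},\qquad \ip{g_{k+1}}{s_k}\ge c_2\ip{g_k}{s_k}.
\]
The \emph{strong} conditions replace the second inequality by $|\ip{g_{k+1}}{s_k}|\le c_2|\ip{g_k}{s_k}|$.
Dropping the index, we recall the standard facts that $\sigma>0$ implies $H_+\succ0$, and that the inverses satisfy
\begin{equation}
\label{eq:B}
B_+=\Bigl(I-\frac{ys\T}{\sigma}\Bigr)B\Bigl(I-\frac{sy\T}{\sigma}\Bigr)+\frac{yy\T}{\sigma},
\qquad \det B_+=\frac{\ip{y}{Hy}}{\sigma}\det B.
\end{equation}

Through Section~\ref{sec:proof}, $f$ satisfies the hypotheses of Theorem~\ref{thm:main}.
On $\cL$ we then have $mI\preceq\nabla^2f\preceq MI$ with $m>0$, and $\nabla^2f$ has a Lipschitz constant $L$.
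We take $n\ge2$, since a dummy variable covers $n=1$.
The constants in $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $n,m,M,L,c_1,c_2$ and $f(x_0)-f_*$, where $f_*=f(x_*)$.
We put
\[
\varepsilon(x)=\sqrt{2(f(x)-f_*)},\qquad\text{so that}\quad \varepsilon(x)\asymp\|x-x_*\|\asymp\|\nabla f(x)\|\quad\text{on }\cL.
\]

\begin{lemma}[Size of a Wolfe step]
\label{lem:wolfe}
There is a constant $K$ such that every weak Wolfe step satisfies
\begin{equation}
\label{eq:step}
|\ip{g_k}{s_k}|\le K\|s_k\|^2,\qquad \|s_k\|^2\le K\bigl(f(x_k)-f(x_{k+1})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The curvature condition gives $(1-c_2)|\ip{g_k}{s_k}|\le\sigma_k\le M\|s_k\|^2$.
Since $f(x_{k+1})\le f(x_k)$, strong convexity gives $\frac m2\|s_k\|^2\le|\ip{g_k}{s_k}|$, and the first Wolfe condition finishes the proof.
\end{proof}

\begin{lemma}[The update as an exact step]
\label{lem:update}
Let $q=\ip{g}{Hg}$ and $\hat g=g-\ip{g}{s}y/\sigma$. Then
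\begin{equation}
\label{eq:split}
B=Q+\frac{gg\T}{q},\qquad B_+=B^-+\frac{yy\T}{\sigma},\qquad B^-:=Q+\frac{\hat g\hat g\T}{q},
\end{equation}
where $Q$ and $B^-$ are positive semidefinite with kernel $\R s$. Moreover $\ip{s}{Bs}=\ip{g}{s}^2/q$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $Q=B-gg\T/q$ is positive semidefinite with kernel $\R Hg=\R s$.
The congruence in \eqref{eq:B} therefore fixes $Q$. It sends $gg\T$ to $\hat g\hat g\T$, and $\ip{\hat g}{s}=0$.
\end{proof}

For a quadratic, $\hat g$ is the gradient after an exact step.
For $f=\frac12\|x\|^2$ the lemma gives
\begin{equation}
\label{eq:quad}
\tr B_+=\tr B+1-\ip{s}{Bs}/\sigma.
\end{equation}
For general $f$, the quantity $\tr(\nabla^2f(x)^{-1}B)$ obeys this law only up to an error of order $(1+\|B\|)\|s\|$.
That is too large, because \eqref{eq:step} bounds $\sum\|s_k\|^2$ but not $\sum\|s_k\|$.
We construct a substitute for which the error proportional to $\|B\|$ is quadratic in $\|s\|$.

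\section{The flag trace and its local geometry}
\label{sec:flag}

\subsection{Definition and first properties}

Call an affine subspace $S\ne\R^n$ \emph{admissible at level} $\mu\le f(x_0)$ if $\min_Sf<\mu$.
Let $\bar x$ be the minimizer of $f$ on $S$, and put
\[
\bar g=\nabla f(\bar x),\qquad \bar A=\nabla^2f(\bar x),\qquad R^2=2(\mu-f(\bar x)).
\]
Let $D_S$ be the matrix of the quadratic form $v\mapsto\min_{w\in S-S}\ip{v-w}{\bar A(v-w)}$. Define
\begin{equation}
\label{eq:J}
J_S^\mu=\frac{\bar g\bar g\T}{R^2}+D_S,\qquad
\pi_S^\mu=\frac{2(f(\bar x)-f_*)}{R^2}+\codim S.
\end{equation}
Since $\bar g\perp S-S$, the matrix $J_S^\mu$ is positive semidefinite with kernel $S-S$.
For $f=\frac12\|x\|^2$, the number $\pi_S^\mu$ is its trace.

\begin{lemma}[Flag decomposition]
\label{lem:flag}
Let $\Gamma$ be a line admissible at level $\mu$, and let $Q\succeq0$ have kernel $\Gamma-\Gamma$.
There are unique affine subspaces $\Gamma=S_1\subsetneq\dots\subsetneq S_p\subsetneq\R^n$ and weights $\gamma_j>0$ with $Q=\sum_j\gamma_jJ_{S_j}^\mu$.
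\end{lemma}

\begin{proof}
The remainder $Q-\gamma_1J_\Gamma^\mu$ must be positive semidefinite with a larger kernel than $Q$.
This holds exactly when $\gamma_1$ is the largest number that leaves it positive semidefinite.
If the remainder is nonzero, then $S_2$ must be $\Gamma$ plus its kernel, and we repeat the argument.
\end{proof}

With this decomposition, put $V_\mu(\Gamma,Q)=\sum_j\gamma_j\pi_{S_j}^\mu$.

Now let $x\in\cL\setminus\{x_*\}$ and $g=\nabla f(x)$, and let $B\succeq0$ be positive definite on $g^\perp$.
Taking a Schur complement, we can write uniquely $B=\ell gg\T+Q$ with $\ell\ge0$ and $Q\succeq0$ singular.
The kernel of $Q$ is a line not orthogonal to $g$, so $\Gamma=x+\ker Q$ is admissible at level $f(x)$.
The \emph{flag trace} of $B$ at $x$ is
\begin{equation}
\label{eq:tau}
\tau(x,B)=2\ell\,(f(x)-f_*)+V_{f(x)}(\Gamma,Q).
\end{equation}
When $B\succ0$, the line $\Gamma$ is the search line.
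The second term depends on $x$ only through $\Gamma$ and $f(x)$. It will therefore change only to second order when $x$ moves along $\Gamma$ by a Wolfe step.

\begin{lemma}[First properties]
\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(i)] \emph{Invariance.} The flag trace is unchanged by affine changes of variables, with $B$ transformed as a quadratic form. It is also unchanged by the rescaling $f\mapsto\lambda^{-2}(f(\lambda\,\cdot)-f_*)$, $x\mapsto x/\lambda$, with $B$ fixed.
\item[(ii)] \emph{Size.} $\tau(x,B)\asymp\tr B$.
\item[(iii)] \emph{Continuity.} $\tau$ is continuous in $(x,B)$ for $B\succ0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from \eqref{eq:J}.
Part (ii) follows from $\tr J_S^\mu\asymp\pi_S^\mu$ and $\|g\|^2\asymp f(x)-f_*$.
For (iii), take a convergent sequence of pairs $(x,B)$. Then $\ell$, $Q$, and $\Gamma$ converge.
The weights are bounded because $\tr J_S^\mu\gtrsim1$.
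Every subsequence thus has a further subsequence along which the weights and the subspaces converge.
After zero weights are discarded, the limit is a flag decomposition of the limiting $Q$, and this decomposition is unique.
\end{proof}

\subsection{Expansion at a point}
\label{sec:local}

Rescaling at a point $x$ with $\lambda=\varepsilon(x)$ gives $f_*=0$ and $f(x)=\frac12$.
On $\{f\le\frac12\}$ the Hessian keeps the bounds $m,M$ and has Lipschitz constant
\[
\delta=L\lambda\lesssim1.
\]
Through Section~\ref{sec:var} we assume that $f$ is \emph{normalized} in this way and that all levels lie in $[\frac14,\frac12]$.

Fix any point $x$ with $\mu=f(x)$ in this range.
\emph{Coordinates adapted at $x$} are affine coordinates in which
\[
x=0,\qquad \nabla^2f(x)=I,\qquad g=(0,\dots,0,\|g\|).
\]
They distort norms by bounded factors, and $\|g\|\asymp1$.
We call the first $n-1$ coordinates \emph{tangential}.
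Taylor expansion of $f$ and $\nabla f$ from $x$ to $x_*$ gives $\kappa:=2f(x)/\|g\|^2=1+O(\delta)$. Put
\[
\Tr_xB=\tr B+(\kappa-1)B_{nn},\qquad\text{so that}\quad \Tr_x(gg\T)=2f(x).
\]
The admissible subspaces through $x$ are
\[
S(\Pi,\zeta)=\{(\xi,t)\in\R^{n-1}\times\R:\ \Pi\xi=t\zeta\},
\]
where $\Pi\ne0$ is an orthogonal projector of $\R^{n-1}$ and $\zeta\in\ran\Pi$. For such an $S$, define
\[
\rho=\sqrt{1+\|\zeta\|^2},\qquad
W(\Pi,\zeta)=\text{tangential block of }J_S^\mu,\qquad
\nu(\Pi,\zeta)=\pi_S^\mu-\Tr_xJ_S^\mu.
\]
A large $\rho$ means that $S$ is nearly tangent to the level set.

We must control derivatives as well as values.
Write $Y=\cO(a)$ if $\|Y\|\lesssim a$ and, along every Lipschitz path $(\Pi,\zeta)$,
\[
\|\dot Y\|\lesssim a\,\bigl(\|\dot\Pi\|+\|\dot\zeta\|/\rho\bigr)
\]
at each time where $\Pi$, $\zeta$, and $\bar A$ are differentiable.
By the product rule, $\cO(a)\cO(b)=\cO(ab)$.

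\begin{lemma}[Local expansion]
\label{lem:local}
\leavevmode
\begin{enumerate}
\item[(i)] \emph{Size.} $W=\Pi W\Pi$, $W\asymp\Pi$ as quadratic forms, and $\tr J_S^\mu\asymp\rho^2$.
\item[(ii)] \emph{Deviation from the quadratic case.} $W-\Pi=\cO(1/\rho)$ and $\nu=\cO(\delta)$.
\item[(iii)] \emph{Dependence on the level.} With $S$ and $x$ fixed, the derivatives at $\mu=f(x)$ satisfy $|\partial_\mu\nu|\lesssim\delta\rho^2$ and $\partial_\mu W=-2vv\T$. Here $v\in\ran\Pi$, and $v=a\zeta+O(1)$ for a scalar $a=O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e=(\zeta,1)/\rho$. The orthogonal projector onto $S$ and the projected gradient are
\[
P=\diag(I-\Pi,0)+ee\T=\cO(1),\qquad h=Pg=\|g\|e/\rho=\cO(1/\rho).
\]
The Hessian bounds on the segment $[0,\bar x]$ give $\|\bar x\|\asymp R\asymp\|h\|\asymp1/\rho$.
The point $\bar x$ solves $P\nabla f(\bar x)+(I-P)\bar x=0$, and the Jacobian $P\bar A+I-P$ has a bounded inverse.
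So $\bar x$ is a $C^1$ function of $P$. With $\omega=\bar g-g-\bar x$,
\[
(P\bar A+I-P)\dot{\bar x}=-\dot h-\dot P\omega.
\]
As $\|\omega\|\lesssim\delta\rho^{-2}$, this shows $\bar x=\cO(1/\rho)$.
The Lipschitz bound on the Hessian now gives
\[
\bar A-I=\cO(\delta\rho^{-1}),\qquad \omega=\cO(\delta\rho^{-2}),\qquad
f(\bar x)-\mu-\ip{g}{\bar x}-\tfrac12\|\bar x\|^2=\cO(\delta\rho^{-3}),
\]
since the last two expressions have derivatives $(\bar A-I)\dot{\bar x}$ and $\ip{\omega}{\dot{\bar x}}$.
From $P\bar g=0$ we get $\bar x=-h-P\omega$. Hence
\begin{equation}
\label{eq:exp}
\bar g=g-h+\cO(\delta\rho^{-2}),\qquad R^2=\|h\|^2+\cO(\delta\rho^{-3}),\qquad D_S=I-P+\cO(\delta\rho^{-1}).
\end{equation}
For the last relation, note that $D_S=\bar A-\bar AP(P\bar AP+I-P)^{-1}P\bar A$ is smooth in $(P,\bar A)$ and equals $I-P$ when $\bar A=I$.
We also have $R^{-2}=\cO(\rho^2)$.

\emph{(i).} The matrix $J_S^\mu$ annihilates $\ker\Pi\times\{0\}$, so $W=\Pi W\Pi$.
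Write a vector $\xi\in\ran\Pi\times\{0\}$ as $\lambda e+\xi'$ with $\xi'\perp S$.
Then $\ip{\xi}{D_S\xi}\asymp\|\xi'\|^2$.
Since $\ip{g}{\xi}=0$ and $\|\bar g-g\|\lesssim R$,
\[
\ip{\bar g}{\xi}=\ip{\bar g}{\xi'}=-\lambda\|h\|+O(R\|\xi'\|).
\]
Thus $\ip{\xi}{J_S^\mu\xi}\asymp\lambda^2+\|\xi'\|^2$.
Finally, $\tr J_S^\mu\asymp\pi_S^\mu=2\mu/R^2+\codim S-1\asymp\rho^2$.

\emph{(ii).} The vector $g$ has no tangential part. By \eqref{eq:exp}, $W$ is therefore the tangential block of $ee\T+I-P=\diag(\Pi,1)$, up to $\cO(\delta/\rho)$.
Next, $\nu=\Xi/R^2+\codim S-\Tr_xD_S$, where $\Xi=2f(\bar x)-\Tr_x(\bar g\bar g\T)$.
By \eqref{eq:exp}, $\codim S-\Tr_xD_S=\cO(\delta)$, and
\begin{gather*}
2f(\bar x)=\kappa\|g\|^2-\|h\|^2+\cO(\delta\rho^{-3}),\\
\|\bar g\|^2=\|g\|^2-\|h\|^2+\cO(\delta\rho^{-2}),\qquad \bar g_n^2=\|g\|^2+\cO(\rho^{-2}).
\end{gather*}
The last relation uses $h_n=\|g\|/\rho^2$.
So $\Xi=(\kappa-1)(\|g\|^2-\bar g_n^2)+\cO(\delta\rho^{-2})=\cO(\delta\rho^{-2})$, and $\nu=\cO(\delta)$.

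\emph{(iii).} Only $R^2$ depends on $\mu$. Hence $\partial_\mu\nu=-2\Xi/R^4$, and $v$ is the tangential part of $\bar g/R^2$.
It lies in $\ran\Pi$ because $\bar g\perp S$, and it has the stated form by \eqref{eq:exp}.
\end{proof}

\subsection{The flag trace in adapted coordinates}

A matrix $B\succeq0$ that is positive definite on $g^\perp$ has the block form
\begin{equation}
\label{eq:block}
B=\begin{pmatrix}T&-Tz\\-z\T T&B_{nn}\end{pmatrix},\qquad T\succ0,\qquad \ip{z}{Tz}\le B_{nn}\le\|B\|.
\end{equation}
Its singular part $Q$ has kernel $\R(z,1)$, and the proper subspaces containing this line are the $S(\Pi,\Pi z)$.
A symmetric matrix annihilating $(z,1)$ is determined by its tangential block.
The flag decomposition is therefore equivalent to the first identity below, and \eqref{eq:tau} becomes the second:
\begin{equation}
\label{eq:F}
T=\sum_j\gamma_jW_j,\qquad \tau(x,B)=\Tr_xB+F(B),\qquad F(B):=\sum_j\gamma_j\nu_j.
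\end{equation}
Here $\Pi_1=I$, the ranges of $\Pi_1,\dots,\Pi_p$ decrease strictly, $\Pi_{p+1}=0$, and
\[
z_j=\Pi_jz,\quad \rho_j=\sqrt{1+\|z_j\|^2},\quad W_j=W(\Pi_j,z_j)=\Pi_j+X_j,\quad \nu_j=\nu(\Pi_j,z_j).
\]
The correction $F$ depends on $B$ only through $(T,z)$. Since $|F|\lesssim\delta\|T\|$,
\begin{equation}
\label{eq:crude}
\tau(x,B)=\tr\bigl(\nabla^2f(x)^{-1}B\bigr)+O(\delta\|B\|).
\end{equation}

We need one variant.
For $\theta\in[0,1]$, replace $W(I,z)$ by $I+\theta(W(I,z)-I)$, leaving $W(\Pi,\cdot)$ for $\Pi\ne I$ and the function $\nu$ unchanged.
Decompose $T$ accordingly, by the procedure of Lemma~\ref{lem:flag}, and call the resulting correction $F^\theta$. Thus $F^1=F$.
The bounds on $W$ in Lemma~\ref{lem:local}(i),(ii) hold uniformly in $\theta$.

\section{Variation of the flag trace}
\label{sec:var}

If all $X_j$ vanished, \eqref{eq:F} would be the spectral decomposition of $T$.
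We show that the $X_j$ perturb it in a triangular way: each layer is influenced only by the earlier ones.

\subsection{Moving a weighted flag}

Given $z$ and a flag, define the norm
\[
|w|_*=\max_l\|\Pi_lw\|/\rho_l\qquad(w\in\R^{n-1}).
\]
Then $|w|_*\le\|w\|$. Also $\|\Pi_lz_j\|\le\|z_l\|$, so $|z_j|_*\le1$ for all $j$.

\begin{lemma}[Triangular estimate]
\label{lem:tri}
Let $\gamma_j\ge0$ be any weights, $T=\sum_j\gamma_jW_j$, and $\beta_l=\gamma_1+\dots+\gamma_l$.
Then $\beta_l\|\Pi_lw\|/\rho_l\lesssim|Tw|_*$ for all $w$ and $l$.
\end{lemma}

\begin{proof}
We have
\[
\Pi_lTw=\Bigl(\beta_{l-1}I+\sum_{j\ge l}\gamma_jW_j\Bigr)\Pi_lw+\sum_{j<l}\gamma_j\Pi_lX_j\Pi_jw.
\]
On $\ran\Pi_l$, the eigenvalues of the operator in parentheses are $\gtrsim\beta_l$.
Since $\|X_j\|\lesssim1/\rho_j$, the numbers $a_l=\beta_l\|\Pi_lw\|/\rho_l$ satisfy $a_l\lesssim|Tw|_*+\sum_{j<l}a_j$.
Induction on $l$ finishes the proof.
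\end{proof}

\begin{lemma}[Variation of a weighted flag]
\label{lem:var}
Fix $x$ and $\theta$.
Let $z$, the weights $\gamma_j>0$, and the nested projectors $\Pi_j$ be Lipschitz functions of $t$ near $t_0$.
Suppose that they and the associated Hessians $\bar A_j$ are differentiable at $t_0$.
Put $T=\sum_j\gamma_jW_j$ and $F=\sum_j\gamma_j\nu_j$. Then, at $t_0$,
\[
|\dot F|\lesssim\delta\,\cN,\qquad \cN:=\|\dot T\|+\max_j|\dot Tz_j|_*+|T\dot z|_*.
\]
\end{lemma}

\begin{proof}
We prove by induction on $l$ that
\begin{equation}
\label{eq:ind}
\gamma_l\|\dot\Pi_l\|\lesssim\cN,\qquad
\gamma_l\max_j\|\dot\Pi_lz_j\|\lesssim\rho_l\cN,\qquad
\gamma_l\|\dot z_l\|\lesssim\rho_l\cN,\qquad
|\dot\gamma_l|\lesssim\cN.
\end{equation}
This suffices, because $\nu_l=\cO(\delta)$.

Assume \eqref{eq:ind} for all indices $i<l$, and let $Y_i$ be the derivative of $\gamma_iX_i$.
Since $X_i=\cO(1/\rho_i)$, we have $\|Y_i\|\lesssim\cN/\rho_i$.
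Differentiating $\gamma_iX_i=\gamma_iX_i\Pi_i$ gives $Y_i=Y_i\Pi_i+\gamma_iX_i\dot\Pi_i$. So for every $j$,
\[
\|Y_iz_j\|\le\|Y_i\|\,\|z_i\|+\|X_i\|\,\gamma_i\|\dot\Pi_iz_j\|\lesssim\cN.
\]
Consequently the matrix
\[
U=T-\sum_{i<l}\gamma_iX_i=\sum_{i<l}\gamma_i\Pi_i+\sum_{i\ge l}\gamma_iW_i
\]
satisfies $\|\dot U\|+\max_j|\dot Uz_j|_*\lesssim\cN$.

The matrix $U$ commutes with $\Pi_l$ for all $t$.
Let $v\in\ran(\Pi_i-\Pi_{i+1})$ at time $t_0$, with $i<l$. Then $Uv=\beta_iv$ and $\Pi_lv=0$.
Differentiating the commutation relation and applying it to $v$ gives
\[
(U-\beta_iI)\dot\Pi_lv=\Pi_l\dot Uv.
\]
The vector $\dot\Pi_lv$ lies in $\ran\Pi_l$, where the eigenvalues of $U-\beta_iI$ are $\gtrsim\gamma_l$. Hence
\begin{equation}
\label{eq:gap}
\gamma_l\|\dot\Pi_lv\|\lesssim\|\Pi_l\dot Uv\|.
\end{equation}
As $\|\dot\Pi_l\|=\|\dot\Pi_l(I-\Pi_l)\|$, this proves the first bound in \eqref{eq:ind}.
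The second follows from the first when $j\ge l$, since then $\|z_j\|\le\rho_l$.
When $j<l$, write $z_j=z_l+\sum_{j\le i<l}(z_i-z_{i+1})$ and apply \eqref{eq:gap} to each difference.
The third bound follows from $\dot z_l=\dot\Pi_lz_1+\Pi_l\dot z$ and Lemma~\ref{lem:tri} with $w=\dot z$.
The first and third bounds give $\gamma_l\|\dot W_l\|\lesssim\cN$.

Finally, fix a unit vector $e\in\ran(\Pi_l-\Pi_{l+1})$ at time $t_0$.
The nonnegative function $\sum_{i>l}\gamma_i\ip{e}{W_ie}$ vanishes at $t_0$, and so does its derivative. Therefore
\[
\dot\gamma_l\ip{e}{W_le}=\ip{e}{\dot Te}-\gamma_l\ip{e}{\dot W_le}-\sum_{i<l}\ip{e}{(\dot\gamma_iW_i+\gamma_i\dot W_i)e}=O(\cN).
\]
Since $\ip{e}{W_le}\asymp1$, the fourth bound follows.
\end{proof}

The number of terms in a flag decomposition may change along a path.
Appendix~\ref{sec:app} shows that this does no harm.
Along all paths used below the sums are Lipschitz, and at almost every time they agree to first order with sums over a differentiable weighted flag.
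We call such times \emph{regular}. It suffices to bound derivatives at these times.

\subsection{Four perturbation bounds}

In adapted coordinates, let $[B]$ be obtained from $B$ by replacing each eigenvalue $\lambda$ by $\max(\lambda,1)$.

\begin{lemma}[Perturbation bounds]
\label{lem:pert}
Let $B$ be as in \eqref{eq:block}.
\begin{enumerate}
\item[(i)] \emph{First layer.} $|F^1(B)-F^0(B)|\lesssim\delta\,\lambda_{\min}(T)$.
\item[(ii)] \emph{Small eigenvalues.} $|F^0([B])-F^0(B)|\lesssim\delta$.
\item[(iii)] \emph{General perturbations.} If $B,B'\succeq I$, then
\[
|F^0(B')-F^0(B)|\lesssim\delta\,(\|B\|+\|B'\|)^{1/2}\,\|B'-B\|.
\]
\item[(iv)] \emph{Change of level.} If $\Gamma$ is admissible at levels $\mu,\mu'\in[\frac14,\frac12]$, then
\[
|V_\mu(\Gamma,Q)-V_{\mu'}(\Gamma,Q)|\lesssim\delta\,\|Q\|\,|\mu-\mu'|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(i).} Vary $\theta$ with $(T,z)$ fixed.
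At a regular value $\theta_0$, let the weights and projectors move, but freeze $\theta=\theta_0$ inside $W_1$.
The resulting sum $\sum_j\gamma_jW_j$ has derivative $-\gamma_1(W(I,z)-I)$, of norm $O(\gamma_1/\rho_1)$.
Lemma~\ref{lem:var} applies with $\cN\lesssim\gamma_1\lesssim\lambda_{\min}(T)$.

\emph{(ii).} Replace each eigenvalue $\lambda$ by $\max(\lambda,t)$ for $0\le t\le1$, and let $T,z$ refer to the matrix at time $t$.
Except at finitely many times, $\dot B$ is a sum of at most $n$ projectors onto unit eigenvectors $(v,\phi)\in\R^{n-1}\times\R$ for the least eigenvalue $t$.
We claim that each of them satisfies
\begin{equation}
\label{eq:eig}
|v|_*\lesssim1/\rho_1.
\end{equation}
Since $\theta=0$, we have $W_1=I$ and $t\le\lambda_{\min}(T)=\gamma_1$.
Put $w=v-\phi z$. The eigenvalue equation gives $Tw=tv$. Hence
\[
\|w\|\le1,\qquad |\phi|\rho_1\le3,\qquad (T-tI)w=t\phi z.
\]
The matrix $T-tI$ is a sum over the same flag, with $\gamma_1$ replaced by $\gamma_1-t\ge0$.
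Let $\beta_l'$ be the partial sums of its weights. Lemma~\ref{lem:tri} gives
\[
\beta_l'\|\Pi_lw\|\lesssim t|\phi|\rho_l.
\]
Suppose that $\rho_l<\rho_1/2$. Then $l\ge2$, so $\beta_l'>0$, and $\|(I-\Pi_l)z\|\ge\rho_1/2$.
Multiplying $(T-tI)w=t\phi z$ by $I-\Pi_l$ removes the terms with $j\ge l$, and yields $t|\phi|\rho_1\lesssim\beta_l'$.
So $\|\Pi_lw\|\lesssim\rho_l/\rho_1$.
This bound is trivial if $\rho_l\ge\rho_1/2$.
Thus $|v|_*\le|w|_*+|\phi|\lesssim1/\rho_1$, which is \eqref{eq:eig}.

By \eqref{eq:block}, the eigenvector contributes $vv\T$ to $\dot T$ and $-(\phi+\ip{v}{z})v$ to $T\dot z$.
As $\|z_j\|\le\rho_1$, \eqref{eq:eig} gives $\cN\lesssim1$.

\emph{(iii).} On the segment from $B$ to $B'$ we have $T\succeq I$, so $\rho_1^2\lesssim\|B\|+\|B'\|$ by \eqref{eq:block}.
Since $T\dot z=\frac{d}{dt}(Tz)-\dot Tz$, we get $\cN\lesssim\rho_1\|B'-B\|$.

\emph{(iv).} Let $\mu_0$ be a regular level between $\mu$ and $\mu'$.
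Choose $x\in\Gamma$ with $f(x)=\mu_0$, and use coordinates adapted there.
As the level varies, $T$ and $z$ are fixed and $V=\Tr_xQ+\sum_j\gamma_j\nu_j$.
By Lemma~\ref{lem:local}(i),(iii), the explicit dependence of the $\nu_j$ on the level contributes $O(\delta\sum_j\gamma_j\rho_j^2)=O(\delta\|Q\|)$ to the derivative.

For the remaining part, freeze the level at $\mu_0$ inside $W_j$ and $\nu_j$.
The sum $\sum_j\gamma_jW_j$ then has derivative $2\sum_i\gamma_iv_iv_i\T$, with $v_i$ from Lemma~\ref{lem:local}(iii). These vectors satisfy
\[
|v_i|_*\lesssim1,\qquad \|v_i\|\lesssim\rho_i,\qquad |\ip{v_i}{z_j}|=|\ip{v_i}{\Pi_iz_j}|\lesssim\rho_i^2.
\]
So Lemma~\ref{lem:var} applies with $\cN\lesssim\sum_i\gamma_i\rho_i^2\lesssim\|Q\|$.
\end{proof}

\section{The one-step estimate and proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\subsection{One DFP step}

We return to the original scaling and prove the analogue of \eqref{eq:quad}.

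\begin{lemma}[Trace law]
\label{lem:law}
Let $x\in\cL$ and $B\succ0$, and let $(x_+,B_+)$ result from a DFP step with $f_*<f(x_+)<f(x)$ and $|\ip{g}{s}|\le K\|s\|^2$.
With $\varepsilon=\varepsilon(x)$,
\[
\tau(x_+,B_+)=\tau(x,B)+1-\frac{\ip{s}{Bs}}{\sigma}+O\Bigl(\varepsilon+\|B\|\frac{\|s\|^2}{\varepsilon}\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume $\ip{g_+}{s}\ne0$. Otherwise we apply the result to slightly shorter steps, with $2K$ in place of $K$, and use Lemma~\ref{lem:basic}(iii).

Normalize at $x$, so that $f(x)=\frac12$ and $\delta=L\varepsilon$.
Let $r\lesssim1$ be the length of the rescaled step and let $\Lambda=\|B\|$.
It suffices to show that the error is $O(E)$, where $E=\delta(1+r^2\Lambda)$.

\emph{The linear part.}
Use coordinates adapted at $x$.
Then $y=s+O(\delta r^2)$, $\sigma\asymp r^2$, $s_n=O(r^2)$, and $1/q\lesssim\Lambda$.
We have $\hat g=g+\lambda y$ with $\lambda=|\ip{g}{s}|/\sigma\asymp|s_n|/r^2\lesssim1$. Thus $\|B^-\|\lesssim\Lambda$, and
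\[
\|\hat g\|^2-\|g\|^2=-\ip{g}{s}^2/\sigma+O(\delta r^2),\qquad \hat g_n^2-g_n^2=O(r^2).
\]
By Lemma~\ref{lem:update},
\begin{equation}
\label{eq:linear}
\Tr_x(B^--B)=-\ip{s}{Bs}/\sigma+O(E),\qquad \Tr_x(yy\T/\sigma)=1+O(\delta).
\end{equation}
If $Kr^2>\frac14$, then $\delta(1+\Lambda)\lesssim E$.
In this case the lemma follows from \eqref{eq:linear} and from \eqref{eq:crude}, applied at $x$ and, after normalizing there, at $x_+$. The two Hessians differ by $O(\delta)$.
So assume $Kr^2\le\frac14$. By convexity,
\[
0<f(x)-f(x_+)\le Kr^2\le\tfrac14.
\]
We pass from $(x,B)$ to $(x,B^-)$, then to $(x_+,B^-)$, and then to $(x_+,B_+)$.

\emph{Exchanging $g$ for $\hat g$.}
We have $F(B)=F(Q)$.
Along the path $Q+t\hat g\hat g\T$, $0\le t\le1/q$, the kernel is spanned by $s=s_n(z,1)$, so $z$ is constant.
Also $\dot T=ww\T$, where $w=\lambda s_nz+O(r^2)$ is the tangential part of $\lambda y$. Now
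\[
\|w\|\lesssim\lambda r,\qquad |w|_*\lesssim r^2,\qquad |\ip{w}{z_j}|\lesssim\lambda r\cdot r/|s_n|\lesssim1.
\]
Hence $\cN\lesssim r^2$, and $|F(B^-)-F(B)|\lesssim\delta r^2/q\lesssim E$. With \eqref{eq:linear},
\[
\tau(x,B^-)=\tau(x,B)-\ip{s}{Bs}/\sigma+O(E).
\]

\emph{Moving along the search line.}
Let $\Gamma=x+\R s$. Since $B^-$ has kernel $\R s$,
\[
\tau(x,B^-)=V_{f(x)}(\Gamma,B^-),\qquad \tau(x_+,B^-)=V_{f(x_+)}(\Gamma,B^-).
\]
By Lemma~\ref{lem:pert}(iv), these differ by $O(\delta\Lambda r^2)$.

\emph{Adding the secant term.}
Now use coordinates adapted at $x_+$, and let $F$ refer to that point.
Again $y=s+O(\delta r^2)$, so $\Tr_{x_+}(B_+-B^-)=1+O(\delta)$.
It remains to show $|F^1(B_+)-F^1(B^-)|\lesssim E$.

Let $(T,z)$ be the blocks of $B^-$.
Since $\ip{g_+}{s}=\ip{g}{s}+\sigma=O(r^2)$, we have $1+\|z\|^2=\|s\|^2/s_n^2\gtrsim r^{-2}$.
By \eqref{eq:block}, $\lambda_{\min}(T)(1+\|z\|^2)\le2\|B^-\|$, so $\lambda_{\min}(T)\lesssim r^2\Lambda$.
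The corresponding eigenvalue for $B_+$ is larger by at most $O(1)$.
By Lemma~\ref{lem:pert}(i),(ii), it therefore suffices to compare $F^0([B_+])$ with $F^0([B^-])$.

Put $u=s/\|s\|$. Then $B_+=B^-+uu\T+O(r)$. Since $B^-u=0$, we have $[B^-+uu\T]=[B^-]$.
The map $[\,\cdot\,]$ is the Frobenius projection onto the convex set $\{B\succeq I\}$, so it is nonexpansive in that norm.
Thus $\|[B_+]-[B^-]\|\lesssim r$.
Lemma~\ref{lem:pert}(iii) bounds the remaining difference by $O(\delta r\sqrt{1+\Lambda})=O(E)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the run never reaches $x_*$. From now on, constants may also depend on $H_0$. Put
\[
\varepsilon_k=\varepsilon(x_k),\quad \tau_k=\tau(x_k,B_k),\quad
a_k=\frac{\ip{s_k}{B_ks_k}}{\sigma_k},\quad b_k=\frac{\ip{y_k}{H_ky_k}}{\sigma_k}.
\]
By Cauchy--Schwarz, $a_kb_k\ge1$. Hence
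\[
\omega_k:=a_k-1+\log b_k=(a_k-1-\log a_k)+\log(a_kb_k)
\]
is a sum of two nonnegative terms.
By Lemma~\ref{lem:basic}(ii), there is a constant $C_0\ge0$ such that
\[
\Psi_k:=\tau_k-\log\det B_k+C_0\ge\tau_k/2\gtrsim\|B_k\|.
\]
By \eqref{eq:step}, $\|s_k\|^2\lesssim\varepsilon_k^2-\varepsilon_{k+1}^2\le2\varepsilon_k(\varepsilon_k-\varepsilon_{k+1})$.
Lemma~\ref{lem:law} and \eqref{eq:B} therefore give
\[
\Psi_{k+1}+\omega_k\le\bigl(1+C(\varepsilon_k-\varepsilon_{k+1})\bigr)\Psi_k+C\varepsilon_k.
\]
The product of the factors on the right is at most $e^{C\varepsilon_0}$. Consequently
\begin{equation}
\label{eq:gronwall}
\Psi_N+\sum_{k<N}\omega_k\lesssim\Sigma_N:=1+\sum_{k<N}\varepsilon_k.
\end{equation}

\emph{(i).} Let $N\ge1$. Since $\Sigma_{2N}\lesssim N$, at least half of the indices $k\in[N,2N)$ have $\omega_k\lesssim1$, and hence $a_k\gtrsim1$.
For these indices, Lemmas~\ref{lem:wolfe} and~\ref{lem:update} give
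\[
1\lesssim a_k=\frac{\ip{g_k}{s_k}^2}{\ip{g_k}{H_kg_k}\,\sigma_k}\lesssim\|B_k\|\frac{\|s_k\|^2}{\varepsilon_k^2}
\lesssim\Sigma_{2N}\Bigl(1-\frac{\varepsilon_{k+1}}{\varepsilon_k}\Bigr).
\]
The sequence $\varepsilon_k$ decreases, so for some $c>0$,
\begin{equation}
\label{eq:boot}
\varepsilon_{2N}\le\varepsilon_N\exp(-cN/\Sigma_{2N}).
\end{equation}
We use this three times.
First, $\Sigma_{2N}\lesssim N$ gives $\varepsilon_N\lesssim N^{-\beta}$ for some $\beta\in(0,1)$.
Then $\Sigma_{2N}\lesssim N^{1-\beta}$, so $\varepsilon_{2N}\le\varepsilon_0\exp(-c'N^\beta)$ with $c'>0$.
Then $\Sigma_N$ is bounded, and \eqref{eq:boot} shows that $\varepsilon_N$ decays geometrically.

\emph{(ii).} By \eqref{eq:gronwall}, $\Psi_k$ is bounded. This bounds $\|B_k\|$ from above and $\det B_k$ away from zero.

\emph{(iii).} By \eqref{eq:gronwall}, $\omega_k\to0$. Hence $a_k\to1$ and $b_k\to1$, and
\[
\ip{B_ks_k-y_k}{H_k(B_ks_k-y_k)}/\sigma_k=a_k-2+b_k\to0.
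\]
By (i) and (ii), the direction $d_k=-H_kg_k$ tends to zero and satisfies $\|(B_k-\nabla^2f(x_*))d_k\|=o(\|d_k\|)$.
Taylor expansion gives
\[
\nabla f(x_k+d_k)=o(\|d_k\|),\qquad f(x_k+d_k)-f(x_k)=\tfrac12\ip{g_k}{d_k}+o(\|d_k\|^2).
\]
Since $-\ip{g_k}{d_k}\asymp\|d_k\|^2$ and $\|d_k\|\asymp\|x_k-x_*\|$, both assertions follow.
\end{proof}

\section{The discrete orbit and proof of Theorem~\ref{thm:sharp}}
\label{sec:orbit}

We first build sequences satisfying \eqref{eq:dfp}, then show that the points are separated, and finally interpolate.
The gradients are those of $\frac12\|x\|^2$, alternately lengthened and shortened by a small amount.
Notation in this section is independent of Sections~\ref{sec:flag}--\ref{sec:proof}.

\subsection{The orbit}

Choose $p>0$ with $p^2/(1+p^2)\in(c_1,c_2)$.
Choose $0<p_0<p_1$ close to $p$, and set $p_{k+2}=p_k$, so that
\[
\varrho_k:=\frac{p_{k+1}}{p_k+1/p_k}\in(c_1,c_2)\quad\text{for all }k.
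\]
Put
\[
\ell_k=p_k+\frac1{p_k}-p_{k+1}>0,\qquad w_k=\frac1{p_k\ell_k}=\frac1{1+p_k(p_k-p_{k+1})},\qquad \varphi(h)=h\log^2h.
\]
Then $w_0>1>w_1$.

Start with an orthonormal pair $u_0,v_0$, a small number $h_{-1}=h_0>0$, $G_0=1$, and $H_0=h_0v_0v_0\T+u_0u_0\T$.
At every stage, set
\begin{equation}
\label{eq:orbit}
x_k=G_k\bigl(v_k-p_k\sqrt{h_{k-1}}\,u_k\bigr),\qquad g_k=(1+\eta_k)x_k,\qquad \eta_k=(-1)^{k+1}\varphi(h_{k-1}).
\end{equation}
Let $u_{k+1}=u_k\cos\psi_k-v_k\sin\psi_k$ be the unit vector along $-H_kg_k$.
Put $v_{k+1}=u_k\sin\psi_k+v_k\cos\psi_k$ and $G_{k+1}=\ip{x_k}{v_{k+1}}$.
Then \eqref{eq:orbit} defines $x_{k+1}$ and $g_{k+1}$, and $s_k$ is parallel to $u_{k+1}$.
Define $H_{k+1}$ by \eqref{eq:dfp}, and let $h_{k+1}=\ip{v_{k+1}}{H_{k+1}v_{k+1}}$.

Below, constants depend only on $p_0,p_1$, and $o(1)$ tends to zero with $h_0$, uniformly in $k$.

\begin{lemma}[Properties of the orbit]
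\label{lem:orbit}
For small $h_0$ the recursion is well defined, $\sigma_k>0$, and $s_k$ is a positive multiple of $-H_kg_k$. Moreover:
\begin{enumerate}
\item[(i)] \emph{Turns and lengths.} $\psi_k\asymp\sqrt{h_k}$, $\|s_k\|\asymp G_k\sqrt{h_k}$, and $1-G_{k+1}/G_k\asymp h_k$.
\item[(ii)] \emph{Slopes.} $\ip{x_{k+1}}{s_k}/\ip{x_k}{s_k}=\varrho_k+o(1)$.
\item[(iii)] \emph{Drift.} $\log(h_k/h_{k+1})=(4(-1)^kw_k+o(1))\,\varphi(h_k)$.
\item[(iv)] \emph{Non-decay.} $h_j\le2h_k$ for $j\ge k$, $\sum_kh_k=o(1)$, and $G_k\downarrow G_\infty\ge\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show inductively that $0<h_k\le h_0$ and
\[
H_k=h_k(v_k-\vartheta_ku_k)(v_k-\vartheta_ku_k)\T+b_ku_ku_k\T,
\]
where $|\vartheta_k|$, $|b_k-1|$, and $|h_{k-1}/h_k-1|$ are at most $h_k^{1/3}$.
This holds for $k=0$. Assume it for $k$, and write $h=h_k$. Then
\[
-H_kx_k/G_k=(p_k+o(1))\sqrt h\,u_k-(1+o(1))h\,v_k,
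\]
so $\psi_k=(1/p_k+o(1))\sqrt h$. It follows that
\[
\frac{G_{k+1}}{G_k}=1-\Bigl(1+\frac1{2p_k^2}+o(1)\Bigr)h,\qquad
-\ip{x_k}{u_{k+1}}=G_k\Bigl(p_k+\frac1{p_k}+o(1)\Bigr)\sqrt h.
\]
Also $-\ip{x_{k+1}}{u_{k+1}}=G_{k+1}p_{k+1}\sqrt h$.
Hence $s_k=ru_{k+1}$ with $r=G_k(\ell_k+o(1))\sqrt h>0$. This proves (i) and (ii).

Next, $y_k=(1+\eta_{k+1})s_k+(\eta_{k+1}-\eta_k)x_k$, and $\eta_{k+1}-\eta_k=(2(-1)^k+o(1))\varphi(h)$.
So we can write $y_k=(r/b_{k+1})(u_{k+1}+\vartheta_{k+1}v_{k+1})$, with
\[
b_{k+1}=1+O(\varphi(h)),\qquad \vartheta_{k+1}=\Bigl(\frac{2(-1)^k}{\ell_k}+o(1)\Bigr)\frac{\varphi(h)}{\sqrt h}.
\]
In particular $\sigma_k>0$.
The first two terms of the update \eqref{eq:dfp} form a rank-one matrix annihilating $y_k$, and the last is $b_{k+1}u_{k+1}u_{k+1}\T$.
Thus $H_{k+1}$ has the required form.
Since $\det H_k=h_kb_k$, the determinant identity \eqref{eq:B} gives
\[
\frac{h_k}{h_{k+1}}=\frac{\ip{u_{k+1}+\vartheta_{k+1}v_{k+1}}{H_k(u_{k+1}+\vartheta_{k+1}v_{k+1})}}{b_k}
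=(\cos\psi_k+\vartheta_{k+1}\sin\psi_k)^2+O(h).
\]
The right side is $1+2\vartheta_{k+1}\psi_k+O(h)$. As $h=o(1)\varphi(h)$, this proves (iii).
It also restores the three inductive bounds.
For even $k$, (iii) and $w_0>w_1$ give $h_{k+1}<h_k$ and $h_{k+2}<h_k$, so the bound $h_k\le h_0$ persists.

Consecutive $h_k$ have ratio $1+o(1)$, so $h_j\le2h_k$ for $j\ge k$.
Put $\lambda_k=\log(1/h_k)$.
For even $k$, (iii) gives $\lambda_{k+2}-\lambda_k\asymp h_k\lambda_k^2$, and hence $1/\lambda_k-1/\lambda_{k+2}\asymp h_k$.
Summing gives $\sum_kh_k\lesssim1/\lambda_0$, and (i) completes the proof of (iv).
\end{proof}

\begin{lemma}[Separation]
\label{lem:sep}
For small $h_0$ and all $j>k$, $\|x_j-x_k\|\gtrsim\sqrt{h_k}$.
\end{lemma}

\begin{proof}
Let $N=\lfloor c/\sqrt{h_k}\rfloor$, with the constant $c>0$ so small that $\psi_k+\dots+\psi_{k+N}\le1$.
If $j\le k+N$, the steps $s_k,\dots,s_{j-1}$ lie in an acute cone.
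As in~\cite{diao}, pairing with the first of them gives $\|x_j-x_k\|\ge\|s_k\|$.

By Lemma~\ref{lem:orbit}(iii), $|\log(h_i/h_k)|\lesssim N\varphi(h_k)=o(1)$ for $k\le i\le k+N$.
Hence $G_k-G_{k+N}\gtrsim Nh_k\gtrsim\sqrt{h_k}$.
If $j>k+N$, then $\|x_j\|\le G_{k+N}+O(h_k)$, while $\|x_k\|\ge G_k$.
\end{proof}

\subsection{The interpolant}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Lemmas~\ref{lem:orbit}(iv) and~\ref{lem:sep}, for a small constant $c>0$ the disks with centers $x_k$ and radii $t_k=c\sqrt{h_k}$ are pairwise disjoint.
Let $\chi$ be smooth, supported in the open unit disk, and equal to $1$ near the origin. Define
\[
f(x)=\tfrac12\|x\|^2+\sum_{k\ge0}\phi_k(x),\qquad
\phi_k(x)=\eta_k\ip{x_k}{x-x_k}\,\chi\Bigl(\frac{x-x_k}{t_k}\Bigr).
\]
For $0\le i\le3$ we have $\|\nabla^i\phi_k\|_\infty\lesssim t_k^{3-i}\log^2t_k$.
The supports are disjoint and $t_k\to0$, so the series converges in $C^2$.
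For small $h_0$ it follows that $\|\nabla^2f-I\|\le\epsilon$.

Between two points at distance $t\le e^{-2}$, the matrix $\nabla^2\phi_k$ changes by at most a constant times $\min(t,t_k)\log^2t_k\le t\log^2t$.
At most two of the supports contain one of the points. This proves \eqref{eq:modulus}.

By construction, $f(x_k)=\frac12\|x_k\|^2$ and $\nabla f(x_k)=g_k$, so the orbit is a DFP run on $f$.
Since $f(x_{k+1})-f(x_k)=\frac12\ip{x_k+x_{k+1}}{s_k}$, Lemma~\ref{lem:orbit}(ii) gives
\[
\frac{\ip{g_{k+1}}{s_k}}{\ip{g_k}{s_k}}=\varrho_k+o(1),\qquad
\frac{f(x_{k+1})-f(x_k)}{\ip{g_k}{s_k}}=\frac{1+\varrho_k}2+o(1).
\]
As $\varrho_0,\varrho_1\in(c_1,c_2)$, the strong Wolfe conditions hold at every step once $h_0$ is small.
Finally, $\|g_k\|\to G_\infty\ge\frac12$.
\end{proof}

\section{Remarks}

\paragraph{Other line searches.}
Parts (i) and (ii) of Theorem~\ref{thm:main} use the line search only through \eqref{eq:step}.
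They therefore hold for Goldstein steps as well.
Theorem~\ref{thm:sharp}, like the example in~\cite{lwwzy}, concerns steps that satisfy the Wolfe inequalities. We do not claim that a particular line-search code selects them.

\paragraph{Size of the constants.}
The inductions in Lemmas~\ref{lem:tri} and~\ref{lem:var} lose a factor for each layer of the flag, and the final rate also depends on $H_0$.
The proof gives no practical complexity bound.

\paragraph{Degenerate convex objectives.}
The theorem of Byrd, Nocedal, and Yuan for the other members of the convex Broyden class also covers convex functions with singular Hessians.
Our adapted coordinates need a positive definite Hessian, and we do not settle that case for DFP.

\appendix
\section{Regularity of the flag decomposition}
\label{sec:app}

Let $t$ range over a compact interval, and let $T(t)\succeq0$ be Lipschitz.
Let $W(t,\Pi)$ and $\nu(t,\Pi)$ be Lipschitz in $(t,\Pi)$, with $W=\Pi W\Pi\asymp\Pi$.
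Decompose $T(t)$ by the procedure of Lemma~\ref{lem:flag}.
Index the terms by rank, as $\gamma^{(i)}W(t,\Pi^{(i)})$, with $\gamma^{(i)}=0$ when rank $i$ does not occur.
Constants in this appendix may depend on the path.

\begin{lemma}[Lipschitz dependence]
\label{lem:reg}
The functions $\gamma^{(i)}$, $\gamma^{(i)}W(t,\Pi^{(i)})$, and $\gamma^{(i)}\nu(t,\Pi^{(i)})$ are Lipschitz.
The projector $\Pi^{(i)}$ is locally Lipschitz where $\gamma^{(i)}>0$.
\end{lemma}

\begin{proof}
Use downward induction on $i$. We may assume that the sum $T^{(i)}$ of the terms of rank at most $i$ is Lipschitz.
Its $i$th largest eigenvalue $\lambda$ is Lipschitz, and $\gamma^{(i)}\asymp\lambda$.
Where $\lambda>0$, $\Pi^{(i)}$ is the projector onto $\ran T^{(i)}$. It is therefore locally Lipschitz, with derivative $O(1/\lambda)$.
On the same set $\gamma^{(i)}$ is locally Lipschitz, being the least eigenvalue of a positive definite pencil on this range.

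At a time of differentiability, take a unit vector $e\in\ran\Pi^{(i)}\cap\ker T^{(i-1)}$.
The function $\ip{e}{T^{(i-1)}e}$ has a minimum at that time, so
\[
\dot\gamma^{(i)}\ip{e}{We}=\ip{e}{(\dot T^{(i)}-\gamma^{(i)}\dot W)e}=O(1).
\]
The three functions thus have bounded derivatives on $\{\lambda>0\}$, and they are $O(\lambda)$ everywhere.
Hence they are Lipschitz, and so is $T^{(i-1)}$.
\end{proof}

The lemma applies to the paths in Sections~\ref{sec:var} and~\ref{sec:proof}.
Indeed, $z$ is Lipschitz along each path, $\bar x$ is a $C^1$ function of the subspace, $\nabla^2f$ is Lipschitz, and $R$ stays away from zero.
For a change of level, we apply it in coordinates adapted at one fixed point of $\Gamma$.

At almost every time $t_0$, all weights are differentiable, and so are the projectors and the Hessians $\bar A$ of the terms present at $t_0$.
Those terms persist near $t_0$.
A weight that vanishes at $t_0$ has derivative zero there, because it is nonnegative, so its terms contribute $o(|t-t_0|)$.
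These are the regular times used in Section~\ref{sec:var}.

\begin{thebibliography}{99}

\bibitem{bn}
R.~H. Byrd and J.~Nocedal.
A tool for the analysis of quasi-Newton methods with application to unconstrained minimization.
\emph{SIAM J. Numer. Anal.}, 26:727--739, 1989.

\bibitem{bny}
R.~H. Byrd, J.~Nocedal, and Y.~Yuan.
Global convergence of a class of quasi-Newton methods on convex problems.
\emph{SIAM J. Numer. Anal.}, 24:1171--1190, 1987.

\bibitem{dai2002}
Y.-H. Dai.
Convergence properties of the BFGS algorithm.
\emph{SIAM J. Optim.}, 13:693--701, 2002.

\bibitem{davidon}
W.~C. Davidon.
Variable metric method for minimization.
\emph{SIAM J. Optim.}, 1:1--17, 1991. First issued as a report in 1959.

\bibitem{dm}
J.~E. Dennis and J.~J. Mor\'e.
A characterization of superlinear convergence and its application to quasi-Newton methods.
\emph{Math. Comp.}, 28:549--560, 1974.

\bibitem{diao}
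R.~Diao.
Counterexamples for BFGS-type methods under arbitrary strong Wolfe constants.
arXiv:2609.09686, 2026.

\bibitem{fp}
R.~Fletcher and M.~J.~D. Powell.
A rapidly convergent descent method for minimization.
\emph{Comput. J.}, 6:163--168, 1963.

\bibitem{lwwzy}
B.~Liu, Z.~Wang, Z.~Wen, L.~Zhang, and Y.~Yuan.
A counterexample to global convergence of classical DFP under the standard strong Wolfe conditions.
arXiv:2608.21708, 2026. Also listed as \emph{On the nonconvergence of the DFP method}.

\bibitem{mascarenhas}
W.~F. Mascarenhas.
The divergence of the BFGS and Gauss Newton methods.
\emph{Math. Program.}, 147:253--276, 2014.

\bibitem{nocedal1992}
J.~Nocedal.
Theory of algorithms for unconstrained optimization.
\emph{Acta Numerica}, 1:199--242, 1992.

\bibitem{powell1971}
M.~J.~D. Powell.
On the convergence of the variable metric algorithm.
\emph{J. Inst. Math. Appl.}, 7:21--36, 1971.

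\bibitem{powell1976}
M.~J.~D. Powell.
Some global convergence properties of a variable metric algorithm for minimization without exact line searches.
In \emph{Nonlinear Programming}, SIAM--AMS Proceedings 9, pages 53--72, 1976.

\end{thebibliography}

\end{document}
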